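# Singular sets of pseudoholomorphic cycles and maps are pseudoholomorphic subvarieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the singular set of a pseudoholomorphic integral cycle, of any dimension in any smooth almost complex manifold, is a union of supports of pseudoholomorphic cycles of lower dimension. In particular, it has locally finite measure in codimension two and is a locally finite union of almost complex submanifolds. We deduce the Rivière–Tian conjecture for closed almost Kähler targets: a weakly pseudoholomorphic map satisfying $d(u^*\omega_N)=0$ has a singular set of locally finite measure in codimension four. The proofs use no center manifold or frequency function.

## 1. Introduction

Let $(M,J)$ be a smooth almost complex manifold of real dimension $2n$. We do not assume that $M$ is compact, or that $J$ is integrable, tamed or real analytic. Dimensions are complex unless called real.

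A **$p$-cycle** is a locally integer rectifiable current $T$ of real dimension $2p$, with $\partial T=0$, whose tangent planes are almost everywhere $J$-invariant and positively oriented. Write $|T|$ for its support and $\Theta(T,x)$ for its density. The set $\operatorname{Reg}T$ consists of the points of $|T|$ near which $T$ is a multiple of a smooth submanifold, and $\operatorname{Sing}T=|T|\setminus\operatorname{Reg}T$.

A **subvariety** is a closed set $V$ that is locally a finite union of supports of cycles. Its dimension is the largest $d$ with $\mathcal H^{2d}(V)>0$. For integrable $J$, these are exactly the analytic sets, by King's theorem [Ki].

### Results

**Theorem A.** *Let $T$ be a $p$-cycle in $(M,J)$.*

1. *There are $d$-cycles $S_d$ in $M$, possibly zero, with*
$$\operatorname{Sing}T=|S_0|\cup\dots\cup|S_{p-1}|.$$
*In particular, $\operatorname{Sing}T$ has locally finite $(2p-2)$-dimensional Hausdorff measure and upper Minkowski content.*
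2. *Every set $\{\Theta(T,\cdot)\ge k\}$, $k\geq1$, is a subvariety.*
3. *$|T|$ is a locally finite disjoint union of connected almost complex submanifolds, on each of which $\Theta(T,\cdot)$ is constant. Each has finite volume in every compact subset of $M$.*

**Theorem B.**

1. *The non-smooth points of a subvariety $V$ form a subvariety that is nowhere dense in $V$. The closures of the connected components of the smooth part, called the irreducible components of $V$, form a locally finite family of supports of cycles.*
2. *Any intersection of subvarieties is a subvariety. So is the preimage of a subvariety under a smooth pseudoholomorphic map.*
3. *If $F$ is a closed almost complex manifold tamed by a symplectic form, the projection to $M$ of a subvariety of $M\times F$ is a subvariety.*

**Theorem C.** *Let $n\ge2$ and let $(N,J_N,\omega_N)$ be a closed almost Kähler manifold. Suppose $u\in W^{1,2}_{\rm loc}(M,N)$ satisfies $du\circ J=J_N\circ du$ almost everywhere and $d(u^*\omega_N)=0$ in distributions. Then $\operatorname{Sing}u$, the complement of the largest open set where $u$ is smooth, is a subvariety of dimension at most $n-2$. In particular it has locally finite $\mathcal H^{2n-4}$ measure.*

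The condition $d(u^*\omega_N)=0$ holds for local strong limits of smooth maps, the class considered in [RT1]. It is also necessary for the conclusion [Ca, §1].

Bellettini [B1, Theorem 1.1 and §2] proved that integral cycles semi-calibrated by $\phi^p/p!$, for a smooth $2$-form $\phi$ of comass one, are locally $p$-cycles for a smooth almost complex structure. In odd ambient dimension one first multiplies by an interval. Theorem A therefore gives the following.

**Corollary D.** *The singular set of an integral cycle semi-calibrated by $\phi^p/p!$ has locally finite $\mathcal H^{2p-2}$ measure. Locally it is a finite union of smooth submanifolds of even real dimension at most $2p-2$.*

### Previous results

*Cycles.* For $p=1$, singularities are isolated. This is due to Taubes [Ta] in real dimension four, to Rivière–Tian [RT2] for locally symplectic $J$, and to De Lellis–Spadaro–Spolaor [DSS] in general. Our argument gives a short new proof, as asked for in [B1].

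For $p\ge2$, Bellettini [B2] proved uniqueness of tangent cones. Extending Almgren's theory, Spolaor [Sp] proved $\dim_{\mathcal H}\operatorname{Sing}T\le2p-2$. Minter–Parise–Skorobogatova–Spolaor [MPSS] proved countable $(2p-2)$-rectifiability.

For area minimizers, measure bounds are known for flat singular points of top density [CS], and locally on each piece of a finite decomposition of the singular set [KW]. Neither result bounds the measure of the whole singular set. Area minimizers in smooth metrics can have fractal singular sets [Li], so the structure in Theorem A does not extend to them.

*Intersections.* Zhang [Z1] treated the intersection of an almost complex submanifold of real dimension four with one of real codimension two. He raised the higher-dimensional and excess cases in [Z2, §2]. Theorem B settles them with subvarieties understood as above. We do not claim parametrizations by smooth compact manifolds, which his definition requires.

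*Maps.* Finiteness of $\mathcal H^{2n-4}(\operatorname{Sing}u)$ was conjectured by Rivière and Tian [RT1, RT2], who proved it for $n=2$ and projective targets. For general almost Kähler targets, the known bound was $\mathcal H^{2n-2}(\operatorname{Sing}u)=0$ [Wa, CR]. For projective targets, Caniato [Ca] recently proved countable $(2n-4)$-rectifiability. He lists local finiteness for $n>2$ as open, even for real-analytic $J$.

### Method

We dilate a cycle in the directions normal to an almost complex submanifold and obtain a conic cycle. Applied to $T^{p+2}$ along the diagonal, this produces a cycle of limiting secant configurations. The configurations that span more than $p$ dimensions lie exactly over $\operatorname{Sing}T$.

This construction adapts Whitney's secant cones and the tangent currents and shadows of Dinh–Sibony [DS]. Their mass bounds are global and cohomological. Our main analytic result, Theorem 3.1, is a local substitute. It combines an isoperimetric inequality on incidence varieties with a Moser iteration in the spirit of [BG]. The bounds must depend on more than the mass of $T$: the curves $w^2=\epsilon P(z)$ can have bounded area and arbitrarily many nodes in a ball.

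## 2. Standard facts

Write $d^cf=-df\circ J$, and $\omega_g=g(J\cdot,\cdot)$ for a Hermitian metric $g$. Let $\omega$ be the standard Kähler form of Euclidean space. Let $\omega_{FS}$ be the Fubini–Study form, with integral one on lines. We use slicing, the coarea formula and the constancy theorem [Fe], and the following facts.

**(F1)** A $p$-cycle is semi-calibrated by $\omega_g^p/p!$, so it has locally bounded mean curvature (see [MPSS, §2]). By monotonicity, $\Theta(T,\cdot)$ exists, is upper semicontinuous, and equals the multiplicity $\|T\|$-almost everywhere. Locally, for $x\in|T|$ and small $r$,
$$cr^{2p}\le\|T\|(B_r(x))\le Cr^{2p},$$
and the lower bound depends only on the ambient structure. By Allard's theorem [Al] and elliptic regularity, points of density one are regular.

**(F2)** Let $J_j\to J$ smoothly on compact sets, and let $T_j$ be $p$-cycles for $J_j$ with locally bounded masses. By Federer–Fleming compactness and semi-calibration, a subsequence converges to a $p$-cycle $T$ for $J$, and the mass measures converge. By (F1), the supports converge too: each point of $|T|$ is a limit of points of $|T_j|$, and a compact set missing $|T|$ eventually misses $|T_j|$.

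**(F3)** A cycle in $\mathbb C^m$ is a locally finite sum of analytic sets with positive integer coefficients [Ki]. If it is a cone with vertex $0$, it is algebraic, and its density at $0$ is its degree [Ch]. Applying this to tangent cones shows that $\Theta(T,x)$ is an integer independent of $g$.

Fix forms $\Omega_q=\chi_q(|w|)\,\omega^q$ on $\mathbb C^m$, where $\chi_q\ge0$ is smooth, compactly supported and constant near $0$. Normalize them to have integral one on $q$-dimensional linear subspaces. Then $D(\Omega_q)=\deg D$ for every $q$-cycle $D$ that is a cone.

**(F4)** Let $\psi$ be a smooth closed $e$-form on a closed Euclidean ball, $e\ge2$. By the Federer–Fleming isoperimetric inequality, every integral $e$-current $R$ supported in the ball satisfies
$$|R(\psi)|\le C_\psi\,\mathbf M(\partial R)^{e/(e-1)}.$$

## 3. A finite volume theorem

Let $B\subset\mathbb C^n$ be the unit ball, with a smooth almost complex structure $J$ and a Hermitian metric $g$ on $\bar B$. Let $A\subset B$ be relatively closed. Let $T$ be a $p$-cycle of finite mass in $B\setminus A$, $p\ge1$, and let $\hat g\ge g$ be a continuous Hermitian metric on $B\setminus A$. Assume the following on $B\setminus A$.

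- **(H1)** $|\omega-\omega_g|_g\le\varepsilon$.
- **(H2)** There are $a>0$ and a smooth map $\varphi$ to some $\mathbb P^\nu$ with $|d\varphi(\tau)|\le C|\tau|_{\hat g}$ and $|\omega+a\varphi^*\omega_{FS}-\omega_{\hat g}|_{\hat g}\le\varepsilon$.
- **(H3)** There are a smooth function $v\ge1$, tending to $\infty$ at every point of $A$, and a smooth $1$-form $\alpha$ with $|d\alpha-\omega_{\hat g}|_{\hat g}\le\varepsilon$. The form $\beta=\alpha+d^cv$ satisfies $|\beta|_g\le Cv$.

Let $\mu$ be the mass measure of $T$ for the metric $\hat g$. Measures are extended by zero to $A$. In integrals, forms are restricted to the tangent planes of $T$ before their norms are taken.

**Theorem 3.1.** *If $\varepsilon\le\varepsilon(n)$, the following hold for every compact $K\subset B$.*

*(a) $\mu(K)<\infty$.*

*(b) Let $\psi$ be a smooth map from $B\setminus A$ to a closed Riemannian manifold $N$, with $|d\psi(\tau)|\le C|\tau|_{\hat g}$. Then the graph $(\mathrm{id},\psi)_*T$ has locally finite mass and no boundary in $B\times N$.*

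*(c) If $\beta$ is bounded, then $\displaystyle\sup_s\int_{K\cap\{s<v<s+1\}}|dv|_{\hat g}^2\,d\mu<\infty$.*

*Proof.* **Step 1: intermediate measures.** On a tangent plane $\Pi$ of $T$, let $b_1^2\ge\dots\ge b_p^2\ge1$ be the Hermitian eigenvalues of $\hat g$ relative to $g$. Put
$$m_k=b_1^2\cdots b_k^2,\qquad \mu_k=m_k\|T\|.$$
Then $\mu_0=\|T\|$ is finite and $\mu_p=\mu$. We fix $k\le p-1$, assume that $\mu_k$ is finite on compact subsets of $B$, and prove the same for $\mu_{k+1}$.

Put $b=b_{k+1}$. Let $h$ be the Hermitian metric on $\Pi$ with the same eigenspaces and with eigenvalues $\max(1,b_i^2/b^2)$. Then
$$g\le h,\qquad \hat g\le b^2h,\qquad \mathrm{vol}_h=m_kb^{-2k}\,\mathrm{vol}_g.\tag{1}$$

Let $\hat\omega$ be any $2$-form with $|\hat\omega-\omega_{\hat g}|_{\hat g}\le\varepsilon$, and put $\Psi=\hat\omega^k\wedge\omega^{p-k-1}$. Identify top-degree forms on $\Pi$ with numbers using $\mathrm{vol}_g$. For covectors $\xi,\xi'$ we claim
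$$\omega\wedge\Psi\ge cm_k,\qquad \hat\omega\wedge\Psi\ge cm_{k+1},\tag{2}$$
$$\xi\wedge(-\xi\circ J)\wedge\Psi\ge cm_k|\xi|_h^2,\qquad |\xi\wedge\xi'\wedge\Psi|\le Cm_k|\xi|_h|\xi'|_h.\tag{3}$$

In an $h$-unitary eigenbasis, $b^{-2}\omega_{\hat g}$ and $\omega_g$ have eigenvalues in $[0,1]$. Those of the first form equal $1$ for $i\le k+1$, and those of the second equal $1$ for $i\ge k+1$. So all $p$ coefficients of the diagonal form $(b^{-2}\omega_{\hat g})^k\wedge\omega_g^{p-k-1}$ lie in $[1,(p-1)!]$. By (1), this form differs from $b^{-2k}\Psi$ by at most $C\varepsilon$ in the $h$-norm. This proves (2) and (3) for small $\varepsilon$.

**Step 2: a Sobolev inequality.** Fix $R_0<1$. We show that, for some $\kappa\in(1,2]$ depending only on the dimensions,
$$\|f\|_{L^\kappa(\mu_k)}\le C\int|df|_h\,d\mu_k\tag{4}$$
for all Lipschitz $f\ge0$ with compact support in $B_{R_0}\setminus A$.

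For almost every $t>0$, the current $R_t=T\llcorner\{f>t\}$ is integral, and $\partial R_t$ has tangent planes $\ker(df|_\Pi)$. Set
$$P(t)=\int m_k\frac{|df|_h}{|df|_g}\,d\|\partial R_t\|.$$
The coarea formula gives $\int_0^\infty P(t)\,dt=\int|df|_h\,d\mu_k$.

For $0\le j\le\min(k,\nu)$, let $G$ be the Grassmannian of linear subspaces of codimension $j$ in $\mathbb P^\nu$, embedded in a Euclidean space. The subspaces through a point $z$ form a compact complex submanifold $G_z\subset G$ of real codimension $2j$. Lift $R_t$ to the bundle
$$\{(x,\Lambda):\Lambda\in G_{\varphi(x)}\}\subset\mathbb C^n\times G$$
by taking its product with the fibre in local trivializations. The lift $\tilde R_t$ is an integral current, and its boundary is the lift of $\partial R_t$.

The fibre integral over the $G_z$ of the suitably normalized invariant volume form of $G$ is $\omega_{FS}^j$. This is Crofton's formula. Hence
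$$\tilde R_t(\omega^{p-j}\wedge\mathrm{vol}_G)=R_t(\omega^{p-j}\wedge\varphi^*\omega_{FS}^j).\tag{5}$$
Since $j<p$, the form on the left is exact on $\mathbb C^n\times G$. It therefore extends to a closed form on the ambient Euclidean space, and (F4) applies to it.

We next bound $\mathbf M(\partial\tilde R_t)$. A tangent plane of $\partial\tilde R_t$ is the orthogonal sum of $T_\Lambda G_{\varphi(x)}$ and the graph of a linear map $\ell$ over $\ker(df|_\Pi)$. Here $\ell$ maps $\Pi$ to the normal space of $G_{\varphi(x)}$ in $G$, which has real dimension $2j$, and
$$|\ell\tau|\le C|d\varphi(\tau)|\le Cb|\tau|_h.$$
The Jacobian of this graph, multiplied by $|df|_g$, is bounded by a finite sum of terms $C|df\wedge\xi_1\wedge\dots\wedge\xi_{2p-1}|_g$. In each term, at most $2j$ of the $\xi_i$ are components of $\ell$, and the others are $g$-unit covectors. By (1), each term is at most $Cb^{2j}|df|_h\,m_kb^{-2k}\le Cm_k|df|_h$. Thus
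$$\mathbf M(\partial\tilde R_t)\le CP(t).$$

Apply (2) with $\hat\omega=\omega+a\varphi^*\omega_{FS}$, expand $\hat\omega^k$, and use (5) and (F4). This gives
$$\mu_k(\{f>t\})\le C\,R_t(\hat\omega^k\wedge\omega^{p-k})\le C\sum_jP(t)^{\kappa_j},\qquad \kappa_j\in(1,2].$$
The left side is also at most $\mu_k(B_{R_0})<\infty$. So it is at most $CP(t)^\kappa$, where $\kappa=\min\kappa_j$. Now (4) follows from $\|f\|_{L^\kappa}\le\int_0^\infty\mu_k(\{f>t\})^{1/\kappa}dt$.

**Step 3: an energy inequality.** Take $\hat\omega=d\alpha$, so that $\Psi$ is closed. Let $0\le\eta\in C_c^\infty(B)$. Let $F\ge0$ be Lipschitz, piecewise smooth, nonincreasing, and zero for large arguments. The form $\eta^2F(v)\,\alpha\wedge\Psi$ has compact support in $B\setminus A$, so $T$ annihilates its differential:
$$T\big((\eta^2F\,d\alpha+\eta^2F'\,dv\wedge\alpha+2\eta F\,d\eta\wedge\alpha)\wedge\Psi\big)=0.$$
Insert $\alpha=\beta-d^cv$ in the last two terms. By (2), (3) and Young's inequality,
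$$\int\eta^2F\,d\mu_{k+1}+\int\eta^2|F'||dv|_h^2\,d\mu_k\le C\int\Big(\eta^2|F'||\beta|_g^2+\eta|d\eta|_gF\,(|dv|_h+|\beta|_g)\Big)d\mu_k.\tag{6}$$

For $0\le\theta<1$, choose $F=(v^{\theta-1}-s^{\theta-1})_+$. Using $|\beta|_g\le Cv$ and absorbing the gradient term, we obtain
$$\int_{\{v<s\}}\eta^2v^{\theta-2}|dv|_h^2\,d\mu_k\le C_\theta\int_{\{v<s\}}(\eta^2+|d\eta|_g^2)\,v^\theta\,d\mu_k.\tag{7}$$

The case $\theta=0$ shows that $|d\log v|_h\in L^2_{\rm loc}(B,\mu_k)$. Hence the cutoffs $\zeta_j=\min(1,(j+1-\log v)_+)$, which vanish near $A$ and increase to $1$ off $A$, satisfy
$$\int_K|d\zeta_j|_h^2\,d\mu_k\to0.\tag{8}$$

**Step 4: integrability of $v$ and $|dv|_h$.** Put $v_s=\min(v,s)$ and let $0<\theta<1$. Apply (4) to $\zeta_j\eta^2v_s^\theta$, use (7), and let $j\to\infty$ using (8). For $r<R\le R_0$ we get, uniformly in $s$,
$$\Big(\int_{B_r}v_s^{\kappa\theta}\,d\mu_k\Big)^{1/\kappa}\le\frac{C_\theta}{(R-r)^2}\int_{B_R}v_s^\theta\,d\mu_k.\tag{9}$$

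We first show that some positive power of $v$ is integrable. Let
$$I(r,s)=\int_{B_r}(v_s/s)^{1/2}\,d\mu_k.$$
By dominated convergence, $I(R_0,s)\to0$ as $s\to\infty$. Splitting the integral at $v=s$ and using (9) with $\theta=1/2$ gives, for $\lambda\ge1$,
$$I(r,\lambda s)\le C\lambda^{-1/2}+C(R-r)^{-2\kappa}I(R,s)^\kappa.\tag{10}$$

Fix $r<R_0$ and $1<\gamma<\kappa$, and set
$$r_j=r+2^{-j}(R_0-r),\qquad \delta_j=\delta_0^{\gamma^j},\qquad s_{j+1}=\delta_j^{-2\kappa}s_j.$$
If $I(r_j,s_j)\le\delta_j$, then (10) gives $I(r_{j+1},s_{j+1})\le C4^{\kappa j}\delta_j^\kappa$. For small $\delta_0$, this is at most $\delta_{j+1}$ for every $j$. Fix such a $\delta_0$, and then choose $s_0\geq 1$ with $I(R_0,s_0)\le\delta_0$. By induction $I(r_j,s_j)\le\delta_j$ for all $j$.

Since $\log s_{j+1}\le C\log(1/\delta_j)$, for $s_j\le s\le s_{j+1}$ we have
$$\mu_k(B_r\cap\{v\ge s\})\le\delta_j\le s^{-1/C}.$$
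So a positive power of $v$ is integrable on $B_r$.

Finitely many applications of (9), with $s\to\infty$, now give $v^\theta\in L^1_{\rm loc}(B,\mu_k)$ for all $\theta<\kappa$. Choose $2-\kappa<\theta<1$. Then (7) and the inequality
$$|dv|_h\le v^{\theta-2}|dv|_h^2+v^{2-\theta}$$
show that $v+|dv|_h\in L^1_{\rm loc}(B,\mu_k)$.

**Step 5: conclusion.** Take $F=\min(1,(2-v/s)_+)$ in (6). The right side is at most $C\int_{\operatorname{spt}\eta}(v+|dv|_h)\,d\mu_k$, uniformly in $s$. So $\mu_{k+1}$ is locally finite in $B$. This completes the induction and proves (a).

For $k=p-1$ we have $h=b_p^{-2}\hat g$, so $|\xi|_h^2\,d\mu_{p-1}=|\xi|_{\hat g}^2\,d\mu$. Taking $F=\min(1,(s+1-v)_+)$ in (6) proves (c).

In (b), the mass of the graph $\Gamma$ over $K$ is at most $C\mu(K)$. If $\sigma$ is a test form supported over $K$, then (8) gives
$$|\Gamma(d\sigma)|=\lim_j|\Gamma(d\zeta_j\wedge\sigma)|\le C\lim_j\int_K|d\zeta_j|_{\hat g}\,d\mu=0.\qquad\blacksquare$$

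## 4. Normal cones

Let $\Delta$ be an almost complex submanifold of codimension $m\geq1$. Near any of its points there are **adapted coordinates** $(t,w)\in U\times\mathbb C^m$, defined for small $w$, with
$$\Delta=\{w=0\},\qquad J(t,0)=J_\Delta(t)\oplus i.$$
In these coordinates,
$$|dw(J\tau)-i\,dw(\tau)|\le C|w||\tau|.\tag{11}$$

Let $\delta_\lambda(t,w)=(t,w/\lambda)$. As $\lambda\downarrow0$, the structures $(\delta_\lambda)_*J$ converge smoothly on compact subsets of $U\times\mathbb C^m$ to
$$J_\infty(\tau,\xi)=\big(J_\Delta\tau,\ i\xi+L(t,\tau)w\big).\tag{12}$$
Here $L(t,\tau)$ is a real-linear endomorphism of $\mathbb C^m$, depending linearly on $\tau$. We call an almost complex structure of the form (12) **linear**. For such a structure, $\pi(t,w)=t$ is pseudoholomorphic and the fibres carry their standard structure.

A cycle in $U\times\mathbb C^m$ is **conic** if its tangent plane at almost every $(t,w)$ contains $\{0\}\times\mathbb Cw$. By Cartan's formula, a conic cycle is invariant under the action of $\mathbb C^*$ on $w$.

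A closed set $A$ is **removable** if, for every open $O$, every cycle in $O\setminus A$ with locally finite mass in $O$ extends by zero to a cycle in $O$. In that case the restrictions of any cycle to $A$ and to its complement are cycles. Removability is local. If $A$ is removable and $A'$ is removable in the complement of $A$, then $A\cup A'$ is removable. In particular, finite unions of removable sets are removable.

**Theorem 4.1.** *Almost complex submanifolds that are closed as subsets are removable. Moreover, let $T$ be a $p$-cycle in an adapted chart. Then the currents $(\delta_\lambda)_*T$ have locally bounded mass as $\lambda\downarrow0$. Every subsequential limit $Q$ is a conic $p$-cycle for $J_\infty$, and*
$$|Q|=\big\{\lim_j\,(t_j,w_j/r_j)\ :\ (t_j,w_j)\in|T|,\ r_j>0,\ r_j\to0\big\}.\tag{13}$$
*In particular, $\pi(|Q|)=|T|\cap\Delta$.*

We call $Q$ a **normal cone** of $T$. The point of (13) is that it allows all sequences $r_j$, not just the sequence defining $Q$. The removability statement is a known theorem of Skoda–El Mir type [El]. The proof of (13) follows an idea used in [B2] when $\Delta$ is a point.

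*Proof.* The case $p=0$ is trivial, and the assertions are local in $t$. After an affine change of $t$ and a dilation of all coordinates, we may work on $B$, with $J$ as close to the standard structure, and the constant in (11) as small, as we wish. Let $g$ be the Hermitian part of the Euclidean metric. Then (H1) holds.

Set $A=\Delta$ and
$$\varphi=[w]\in\mathbb P^{m-1},\qquad v=1-\log|w|,\qquad \alpha_0=\frac{\operatorname{Im}\langle dw,w\rangle}{|w|^2}.$$
Then $d\alpha_0=a\varphi^*\omega_{FS}$ for a constant $a>0$. Let $\alpha$ be $\alpha_0$ plus a smooth primitive of $\omega$.

By (11), $\alpha+d^cv$ is bounded, and $d\varphi$ differs from its complex-linear part $\partial\varphi$ by a map of arbitrarily small norm. So (H2) and (H3) hold with $\hat g=g+a|\partial\varphi|^2$. Thus Theorem 3.1 applies to every cycle of finite mass in $B\setminus\Delta$. Part (b), with $\psi$ constant, proves removability.

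The cycle $T\llcorner\Delta$ is fixed by $\delta_\lambda$ and satisfies all the remaining assertions. We may therefore assume that $T$ has no mass on $\Delta$.

*Mass bound.* Put $\tilde g=\hat g+dv^2+(d^cv)^2$. Then $|dw|^2/|w|^2\le C\tilde g$. On a tangent plane of $T$, the volume factor of $\tilde g$ relative to $g$ is $m_p(1+|dv|_{\hat g}^2)$.

Where $\rho=|w|/\lambda\le R$, the pullback of the Euclidean metric by $\delta_\lambda$ is at most $C(g+\rho^2\tilde g)$. Since $\tilde g\ge g$, the Jacobian of $\delta_\lambda$ on $T$ is at most
$$C+C_R\,\rho^2\,m_p(1+|dv|^2_{\hat g}).$$
By Theorem 3.1(a) and (c), the second term has integral at most $C_Re^{-2l}$ on the shell $e^{-l-1}R<\rho\le e^{-l}R$, for $t$ in a compact set. Summing over $l\geq0$ gives the bound.

By (F2), we may now take a limit cycle $Q=\lim(\delta_{\lambda_j})_*T$.

*The limit is conic.* The map $\Phi(t,w)=(t,[w])$ is invariant under $\delta_\lambda$, and its Jacobian on $T$ is at most $Cm_p$. Let $\sigma$ be a smooth $2p$-form on $U\times\mathbb P^{m-1}$, and let $\chi$ be a test function on $\{w\ne0\}$. For a suitable compact $K$,
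$$|(\delta_\lambda)_*T(\chi\,\Phi^*\sigma)|\le C\mu(K\cap\{0<|w|\le C\lambda\})\to0.$$
So almost every tangent plane of $Q$ off $\{w=0\}$ contains a nonzero vector of $\ker d\Phi=\{0\}\times\mathbb Cw$. Being $J_\infty$-invariant, it contains this whole line.

*The support.* The inclusion $\subset$ in (13) follows from (F2). So does the reverse inclusion at points with $w=0$, since $|T|\cap\Delta$ lies in the support of every dilate.

Suppose that $(t,w)$, with $w\ne0$, belongs to the right side of (13) but not to $|Q|$. Let $\Gamma$ be the graph of $\varphi$ over $T$. By Theorem 3.1(b), it has no boundary in $B\times\mathbb P^{m-1}$. Its support contains $z=(t,0,[w])$.

Since $|Q|$ is $\mathbb C^*$-invariant, (F2) gives a neighbourhood $O$ of $(t,[w])$ such that $|T|$ misses $\Phi^{-1}(O)\cap\{|w'|=\lambda_j\}$ for large $j$. Hence $\Gamma_j=\Gamma\llcorner\{|w'|<\lambda_j\}$ has no boundary in a fixed coordinate ball $B_\rho(z)$. Its mass in this ball tends to zero.

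By (2), the closed form $(\omega+a\omega_{FS})^p$ is at least $c>0$ on the unit tangent planes of $\Gamma$. Put $M(r)=\|\Gamma_j\|(B_r(z))$, which is positive for $r>0$. Slicing and (F4) give
$$M(r)\le C\,M'(r)^{2p/(2p-1)}$$
for almost every $r<\rho$. Hence $M(\rho)\ge c\rho^{2p}$ uniformly in $j$, a contradiction. ∎

## 5. Shadows and secant cones

Let $U$ be an almost complex manifold and let $\pi:U\times F\to U$ be the projection. We consider cycles $Q$ in $U\times F$ in two situations.

- **(I)** $F=\mathbb C^m$, the structure is linear, and $Q$ is conic. The forms $\Omega_q$ are those of (F3).
- **(II)** $F$ is closed and tamed by a symplectic form $\omega_F$, the structure is the product, and $Q$ is any cycle. After perturbing and scaling, $\omega_F$ has integral periods. Put $\Omega_q=\omega_F^q$.

In both situations $\pi(|Q|)$ is closed. Also, $D(\Omega_q)$ is a positive integer for every nonzero $q$-cycle $D$ in $F$, assumed to be a cone in (I).

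**Lemma 5.1.** *For $0\le q\le\dim Q$, the current $S(\sigma)=Q(\pi^*\sigma\wedge\Omega_q)$ on $U$, called a shadow of $Q$, has no boundary.*

*Proof.* We must show $Q(\pi^*\sigma'\wedge d\Omega_q)=0$ for all test forms $\sigma'$. In (II), $d\Omega_q=0$. In (I), $d\Omega_q=\chi_q'\,d|w|\wedge\omega^q$ vanishes near $w=0$. Elsewhere, the contraction of $\pi^*\sigma'\wedge d\Omega_q$ with the nonzero vector $(0,iw)$ vanishes, and this vector is tangent to $Q$. ∎

Now let $U\subset\mathbb R^{2n}$ be a chart of $M$. Choose complex-linear isomorphisms $E(x):(\mathbb R^{2n},J(x))\to\mathbb C^n$ depending smoothly on $x$. Then
$$t=x_0,\qquad w_l=E(x_0)(x_l-x_0)\quad(1\le l\le k)$$
are adapted coordinates along the diagonal of $U^{k+1}$. A **secant cone** of cycles $T_0,\dots,T_k$ is a normal cone of their product in these coordinates. The operator $L$ in (12) then acts on each $w_l$ separately, by the same endomorphism of $\mathbb C^n$.

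For a $q$-cycle $T$, put
$$\iota_{x,r}(y)=E(x)(y-x)/r,\qquad \theta_T(x,r)=\big((\iota_{x,r})_*T\big)(\Omega_q).$$
This function is continuous for small $r>0$. By (F1)–(F3), it is bounded locally in $x$, uniformly in small $r$, and tends to $\Theta(T,x)$ as $r\to0$.

**Proposition 5.2.** *If $T_0$ and $T$ are cycles, so is $\Theta(T,\cdot)\,T_0$. Every $p$-cycle $T$ satisfies $\mathcal H^{2p}(\operatorname{Sing}T)=0$.*

*Proof.* Let $q=\dim T$, and let $Q$ be a secant cone of $T_0,T$ along a sequence $\lambda_j$. Let $\sigma$ be a test form of degree $2\dim T_0$. It has top degree on $T_0$, so Fubini's theorem and dominated convergence give
$$Q(\pi^*\sigma\wedge\Omega_q)=\lim_jT_0\big(\theta_T(\cdot,\lambda_j)\,\sigma\big)=T_0\big(\Theta(T,\cdot)\,\sigma\big).$$
The first claim follows from Lemma 5.1.

Write $\Theta=\Theta(T,\cdot)$. By iteration, $\Theta^kT$ has no boundary for any $k\geq 0$. Locally $\Theta$ takes finitely many values, so the indicator of $\{\Theta=l\}$ is a polynomial in $\Theta$. Hence $T_l=l^{-1}\,T\llcorner\{\Theta=l\}$ is a cycle of multiplicity one for each $l\geq1$, and
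$$\Theta=\sum_l l\,\Theta(T_l,\cdot).$$
At $\|T_l\|$-almost every $x$ we have $\Theta(x)=l$ and $\Theta(T_l,x)=1$. Such a point lies in no other $|T_{l'}|$, and it is regular for $T_l$ by (F1). So it is regular for $T$. Thus $\|T\|(\operatorname{Sing}T)=0$, and the lower density bound finishes the proof. ∎

**Lemma 5.3.** *Let $T$ be a $p$-cycle. Suppose $x_j\to x$ and $\Theta(T,x_j)<\Theta(T,x)$. Then there are $r_j\to0$ such that a subsequence of $(\iota_{x_j,r_j})_*T$ converges to a $p$-cycle $D$ in $\mathbb C^n$ that is not a cone with vertex $0$.*

*Proof.* Choose $\rho_j\to0$ so slowly that $\theta_T(x_j,\rho_j)\to\Theta(T,x)$. On the other hand, $\lim_{r\to0}\theta_T(x_j,r)\le\Theta(T,x)-1$. So for large $j$ there is $r_j<\rho_j$ with
$$\theta_T(x_j,r_j)=\Theta(T,x)-\tfrac12.$$
By (F1) and (F2), a subsequential limit $D$ exists. Since $D(\Omega_p)$ is not an integer, $D$ is not a cone. ∎

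## 6. The singular set

Let $\mathsf S(r)$ be the following statement:

> In every almost complex manifold, the singular set of every cycle of dimension $d\le r$ is a subvariety of dimension less than $d$.

The statement $\mathsf S(0)$ is trivial.

**Lemma 6.1.** *Assume $\mathsf S(r)$. If $Z$ is a subvariety of dimension at most $r$ and $\pi$ is a pseudoholomorphic submersion, then $\pi^{-1}(Z)$ is removable.*

*Proof.* We use induction on $\dim Z$. It suffices to treat $Z=|S|$ for a cycle $S$. The set $\pi^{-1}(\operatorname{Sing}S)$ is removable by induction. In its complement, $\pi^{-1}(\operatorname{Reg}S)$ is removable by Theorem 4.1. ∎

The **rank** of a cycle $Q$ in $U\times F$ is the essential supremum of the complex rank of $d\pi$ on its tangent planes. By Proposition 5.2, it equals the maximal rank of $\pi$ on $\operatorname{Reg}Q$. So if the rank is $r$, then $\pi(|Q|)$ contains an $r$-dimensional submanifold.

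**Proposition 6.2.** *In situation (I) or (II), let $Q\ne0$ have rank $r$, and assume $\mathsf S(r)$. Then $\pi(|Q|)$ is a subvariety of dimension $r$.*

*Proof.* Put $q=\dim Q-r$, and let $S$ be the shadow defined by $\Omega_q$. We first show that $S$ is an $r$-cycle.

Let $W\subset\operatorname{Reg}Q$ be the relatively open set where $\pi$ has rank $r$. By the constant rank theorem, $Y=\pi(W)$ is a countable union of $r$-dimensional almost complex submanifolds. We give it the complex orientation.

For $x\in Y$, let $Q_x$ be integration over $W\cap\pi^{-1}(x)$, with the complex orientation and the multiplicities of $Q$. By the coarea formula [Fe, 3.2.22], $Q_x$ has locally finite mass in $F$ for $\mathcal H^{2r}$-almost every $x\in Y$. Moreover,
$$Q(\pi^*\sigma\wedge\psi)=\int_YQ_x(\psi)\,\sigma\tag{14}$$
for test forms $\sigma$ of degree $2r$ on $U$ and $\psi$ of degree $2q$ on $F$. Here we used that $\pi^*\sigma$ vanishes on almost every tangent plane outside $W$.

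The form $\pi^*d\sigma$ has degree $2r+1$, so it vanishes on almost every tangent plane of $Q$. Since $\partial Q=0$, it follows that $Q(\pi^*\sigma\wedge d\psi')=0$ for every test form $\psi'$ on $F$. Use (14) with a countable dense family of $\psi'$. We find $\partial Q_x=0$ for almost every $x\in Y$.

For these $x$, the current $Q_x$ is a nonzero $q$-cycle, and is a cone in (I). So $Q_x(\Omega_q)$ is a positive integer. By (14) and Lemma 5.1, $S$ is an $r$-cycle with $|S|=\bar Y\subset\pi(|Q|)$.

By Lemma 6.1, $Q'=Q\llcorner\pi^{-1}(U\setminus|S|)$ is a cycle, and it is conic in (I). It has no mass on $W$, so it is zero or has rank less than $r$. Since
$$\pi(|Q|)=|S|\cup\pi(|Q'|),$$
induction on the rank finishes the proof. ∎

**Theorem 6.3.** *$\mathsf S(p)$ holds for every $p$.*

*Proof.* Assume $\mathsf S(p-1)$, and let $T$ be a $p$-cycle in a chart $U$. Let $Q$ be a secant cone of $p+2$ copies of $T$. It is a conic cycle in $U\times(\mathbb C^n)^{p+1}$. Put
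$$Z_l=\{(x,w_1,\dots,w_{p+1}):\dim_{\mathbb C}\operatorname{span}(w_1,\dots,w_{p+1})=l\},\qquad Z=Z_0\cup\dots\cup Z_p.$$
Let $Q'$ be the restriction of $Q$ to the complement of $Z$.

*$Q'$ is a cycle.* The cycle $Q$ is invariant under $(x,w)\mapsto(x,iw)$. So its tangent planes are invariant under the structure (12) for both operators $L$ and $i^{-1}Li$.

Formula (12) defines an almost complex structure exactly when $L(x,J\tau)=-iL(x,\tau)$. This condition is linear in $L$. Thus all convex combinations of the two structures are almost complex structures preserving the tangent planes of $Q$. By continuity, they orient these planes in the same way.

In particular, $Q$ is a cycle for the averaged structure $J'$, whose operator $L'=\frac12(L+i^{-1}Li)$ is complex linear. The vector $(L'w_1,\dots,L'w_{p+1})$ is tangent to the $GL(n,\mathbb C)$-orbit of $w$. Hence each $Z_l$ is a $J'$-complex submanifold. Applying Theorem 4.1 to one stratum at a time shows that $Z$ is removable for $J'$. So $\partial Q'=0$, and $Q'$ is a conic cycle.

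*We have $\pi(|Q'|)=\operatorname{Sing}T$.* At a regular point of $T$, all limiting secants lie in the tangent plane. By (13), the part of $|Q|$ over $U\setminus\operatorname{Sing}T$ is therefore contained in $Z$. This gives $\pi(|Q'|)\subset\operatorname{Sing}T$.

Conversely, let $x\in\operatorname{Sing}T$. If the density were constant on $|T|$ near $x$, then $T/\Theta(T,x)$ would be a cycle of density one there, and $x$ would be regular. By upper semicontinuity, there are thus $x_j\to x$ in $|T|$ with $\Theta(T,x_j)<\Theta(T,x)$.

Let $D$ be the cycle given by Lemma 5.3. It is not a cone, so by the constancy theorem it is not supported in a $p$-dimensional linear subspace. Choose complex linearly independent vectors $w_1,\dots,w_{p+1}\in|D|$. By (F2), each is a limit of vectors $E(x_j)(y_j-x_j)/r_j$ with $y_j\in|T|$. By (13),
$$(x,w_1,\dots,w_{p+1})\in|Q|\setminus Z\subset|Q'|.$$

Finally, $\mathcal H^{2p}(\operatorname{Sing}T)=0$ by Proposition 5.2. So $Q'$ is zero or has rank at most $p-1$. Proposition 6.2 now proves $\mathsf S(p)$. ∎

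Lemma 6.1 and Proposition 6.2 therefore hold unconditionally. In particular, every subvariety is removable.

## 7. Proofs of Theorems A and B

### Proof of Theorem B

*Finite intersections and preimages.* Locally, $|T_0|\cap|T_1|$ is the projection of the support of a secant cone of $T_0,T_1$. It is a subvariety by Proposition 6.2. So finite intersections of subvarieties are subvarieties.

For a pseudoholomorphic map $f:M\to M'$, identify $M$ with the graph of $f$. Then $f^{-1}(V')$ is the intersection of this graph with $M\times V'$, and so is a subvariety whenever $V'$ is.

*Components.* Let $T$ be a cycle and let $\Sigma$ be a connected component of $\operatorname{Reg}T$. Since $\operatorname{Sing}T$ is removable, the integration current $[\Sigma]$ is a cycle. By the lower bound in (F1), these components form a locally finite family.

The closure $X=\bar\Sigma$ satisfies an identity principle. For every subvariety $V'$,
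$$X\subset V'\qquad\text{or}\qquad\dim(X\cap V')<\dim X.\tag{15}$$
Indeed, $[\Sigma]\llcorner V'$ is a cycle, so by the constancy theorem it equals $[\Sigma]$ or $0$.

Thus, in a neighbourhood of any point, a subvariety $V$ is a locally finite union of such sets $X_i=\bar\Sigma_i$. We may assume that none is contained in another.

Suppose $V$ is a connected submanifold near $x$. By the constancy theorem, some $X_i$ contains that submanifold. By (15), no other $X_j$ passes through $x$. Consequently the non-smooth set of $V$ is locally
$$\bigcup_i\operatorname{Sing}[\Sigma_i]\ \cup\ \bigcup_{i\ne j}(X_i\cap X_j).$$
This is a subvariety, and it is nowhere dense in $V$.

In each dimension, the smooth part of $V$ has locally finite volume in $M$. By removability, its connected components define cycles in $M$, and by (F1) they form a locally finite family. This proves B(1). The closures of these components again satisfy (15).

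Summing the components of each dimension shows that every subvariety is globally a finite union of supports of cycles. So Proposition 6.2 proves B(3).

*Arbitrary intersections.* Fix a compact set $K$. To a subvariety $V$ associate the vector $(e_n,\dots,e_0)$, where $e_d$ is the number of its $d$-dimensional components meeting $K$. If $V'\subset V$ and $V'\cap K\ne V\cap K$, then (15) shows that the vector of $V'$ is lexicographically smaller. This order is a well-ordering. Hence any intersection of subvarieties agrees on $K$ with a finite subintersection. This completes B(2). ∎

### Proof of Theorem A

**Part 1.** Combine Theorem 6.3 and B(1). By (F1), an $r$-separated subset of $|S_d|$ in a compact set has at most $Cr^{-2d}$ points. This gives the Hausdorff and Minkowski bounds.

**Part 2.** Write $\Theta=\Theta(T,\cdot)$. We prove by induction on $\dim V$ that $V\cap\{\Theta\ge k\}$ is a subvariety for every subvariety $V$ of an open subset of $M$. It suffices to treat an irreducible component $X$, of dimension $d\ge1$.

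By Proposition 5.2 and the constancy theorem, $\Theta$ equals a constant $c_X$ almost everywhere on $X$. By upper semicontinuity, $\Theta\ge c_X$ on $X$. So it is enough to show that $X\cap\{\Theta>c_X\}$ lies locally in a subvariety of $X$ of dimension less than $d$.

Work in a chart $U$, and let $Y\subset U\times\mathbb C^n$ be the support of a secant cone of $[X],T$. It has dimension at most $d+p$. By B(2) and (F3), its fibres $Y_x$ are algebraic cones, possibly empty. Put
$$O=\{x\in X:\dim Y_x\le p\}.$$
The set $O$ has full $\mathcal H^{2d}$ measure in $X$, by Eilenberg's inequality [Fe, 2.10.25]. It is also relatively open. Indeed, $\dim Y_x\le p$ means that some linear subspace of dimension $n-p$ meets $Y_x$ at most in $0$, and $Y$ is closed.

Suppose $x\in X$ and $\Theta(x)>c_X$. Apply Lemma 5.3 to points $x_j\in X$ of density $c_X$. By (13), the resulting cycle $D$ is supported in $Y_x$. If $\dim Y_x\le p$, every irreducible component of $|D|$ would be a component of the cone $Y_x$, and $D$ would be a cone. Hence $x\notin O$.

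It remains to show that $X\setminus O$ is a subvariety. Put $l=d+1$ and
$$Y^{(l)}=\{(x,w_1,\dots,w_l):w_1,\dots,w_l\in Y_x\}.$$
By B(2), this is a subvariety for the linear structure in which $L$ acts on each $w_i$ separately. Its smooth part is $\mathbb C^*$-invariant, so its irreducible components define conic cycles.

Let $Y^*$ be the union of the components of dimension at least $l(p+1)$. By Proposition 6.2, $\pi(Y^*)$ is a subvariety. If $x\in X\setminus O$, the fibre $Y_x^l$ has dimension at least $l(p+1)$, so it meets $Y^*$. On the other hand, the constant rank theorem shows that a component meeting $\pi^{-1}(O)$ has dimension at most $d+lp<l(p+1)$. Thus $X\setminus O=\pi(Y^*)$, as required.

**Part 3.** Given a subvariety $V$ of dimension $d$, let $V'$ be the union of the following sets:

- the non-smooth set of $V$;
- the components of $V$ of dimension less than $d$;
- the sets $X\cap\{\Theta>c_X\}$, for the $d$-dimensional components $X$.

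Then $V'$ is a subvariety of dimension less than $d$, and $V\setminus V'$ is an almost complex submanifold on which $\Theta$ is locally constant. Its connected components define cycles by removability, so they form a locally finite family. Start with $V=|T|$ and repeat. ∎

## 8. Proof of Theorem C

We use one known result about such maps. By almost monotonicity [CR], the limit
$$\vartheta(x)=\lim_{r\to0}r^{2-2n}\int_{B_r(x)}|du|^2$$
exists at every point. Together with Wang's $\varepsilon$-regularity theorem [Wa], this gives $\operatorname{Sing}u=\{\vartheta>0\}$ and $\mathcal H^{2n-2}(\operatorname{Sing}u)=0$. See also [Ca, §1].

Put $A=\operatorname{Sing}u$ and $\sigma=u^*\omega_N$. The form $\sigma$ is locally integrable, closed, $J$-invariant, and nonnegative on complex lines. It is smooth off $A$. After rescaling a chart, we work on a neighbourhood of $\bar B$ where $J$ is close to the standard structure and $|\omega-\omega_g|_g\le\varepsilon/2$.

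Since $J$ need not be integrable, $\sigma$ need not have a potential. The following approximate potential is enough.

**Lemma 8.1.** *On $B\setminus A$ there are a smooth function $v\ge1$, tending to $\infty$ at every point of $A$, and a smooth $1$-form $\alpha_1$ with*
$$d\alpha_1=\sigma,\qquad|\alpha_1+d^cv|\le Cv.$$

*Proof.* Extend $J$ and $g$ from a neighbourhood of $\bar B$ to an almost Hermitian structure on a torus. Let $G$ be the Green operator of its Hodge Laplacian. Put $s=\chi\sigma$, where $\chi\ge0$ is a cutoff equal to $1$ near $\bar B$. Let $f=\langle s,\omega_g\rangle$. Positivity gives $|s|\le Cf$, and $ds$ vanishes near $\bar B$.

The Kähler identities hold on an almost Hermitian manifold up to terms of order zero. Since $s$ is $J$-invariant, they give
$$d^*s=-d^cf+P_0s+P_1\,ds,$$
where $P_0,P_1$ are smooth bundle maps.

By the Hodge decomposition, $s-dGd^*s$ is the sum of $d^*G\,ds$ and a harmonic form. Near $\bar B$ it is smooth and closed, so it has a smooth primitive. Adding that primitive to $Gd^*s$ gives a form $\alpha_1$ with $d\alpha_1=\sigma$ on $B$ and
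$$\alpha_1+d^cGf=(d^cG-Gd^c)f+GP_0s+(\text{a form smooth on }\bar B).\tag{16}$$

The operator $G$ is pseudodifferential of order $-2$, with the same scalar principal symbol in every degree. Hence $d^cG-Gd^c$ and $GP_0$ have order $-2$. As $2n>2$, their kernels are bounded by $C\operatorname{dist}(x,y)^{2-2n}$. The right side of (16) is therefore bounded by $C(1+I)$, where
$$I(x)=\int\operatorname{dist}(x,y)^{2-2n}f(y)\,dy.$$

The scalar Green function is at least $c\operatorname{dist}(x,y)^{2-2n}-C$. So $v=Gf+C'$ satisfies $v\ge1+cI$ for large $C'$. This proves the required inequality.

The function $I$ is lower semicontinuous, and it is infinite wherever $\vartheta>0$. Thus $v\to\infty$ at $A$. By pseudolocality, $v$ and $\alpha_1$ are smooth on $B\setminus A$. ∎

*The graph is a cycle.* We apply Theorem 3.1 with $p=n$, $T=[B\setminus A]$ and $\hat g=g+u^*g_N$. Then $\omega_{\hat g}=\omega_g+\sigma$. Adding a primitive of $\omega$ to $\alpha_1$ gives (H3).

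For (H2), choose a closed $2$-form $\omega'$ on $N$ with rational periods and $|\omega'-\omega_N|\le\varepsilon/2$. By Tischler's theorem [Ti], every closed $2$-form with integral periods on a closed manifold is the pullback of $\omega_{FS}$ by a smooth map to a projective space. So $\omega'=a\,\iota^*\omega_{FS}$ for some $a>0$ and some smooth $\iota:N\to\mathbb P^\nu$. The map $\varphi=\iota\circ u$ satisfies (H2).

By Theorem 3.1(b), the graph of $u$ over $M\setminus A$ defines an $n$-cycle in $M\times N$. Its closure $Y$ is therefore a subvariety.

*The singular set is a subvariety.* By B(2),
$$W=\{(x,y,y'):(x,y)\in Y,\ (x,y')\in Y\}$$
is a subvariety of $M\times N\times N$. Let $W'$ be the union of its irreducible components not contained in $\{y=y'\}$. By B(3), the projection $Z$ of $W'$ to $M$ is a subvariety.

By (15), the points with $y\ne y'$ are dense in $W'$. They lie over $A$, so $Z\subset A$.

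Over $M\setminus Z$, each fibre of $Y$ is a single point. Since $Y$ is closed and $N$ is compact, $u$ has a continuous representative there. Let $x\notin Z$. Near $u(x)$, write $\omega_N=d\gamma$, with $\gamma$ vanishing at $u(x)$. For a cutoff $\eta\geq0$ supported near $x$, integration by parts gives
$$\int\eta^2|du|^2\le C\int\eta^2\,d(u^*\gamma)\wedge\omega_g^{n-1}\le C\sup_{\operatorname{spt}\eta}|\gamma\circ u|\int(\eta^2+\eta|d\eta|)\,|du|.$$
By the Cauchy–Schwarz inequality,
$$r^{2-2n}\int_{B_r(x)}|du|^2\le C\sup_{B_{2r}(x)}|\gamma\circ u|^2\to0.$$
So $x\notin A$.

Thus $A=Z$ is a subvariety. Since $\mathcal H^{2n-2}(A)=0$, its dimension is at most $n-2$. ∎

## References

[Al] W. K. Allard, *On the first variation of a varifold*, Ann. of Math. 95 (1972).

[B1] C. Bellettini, *Semi-calibrated 2-currents are pseudoholomorphic, with applications*, Bull. London Math. Soc. 46 (2014).

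[B2] C. Bellettini, *Uniqueness of tangent cones to positive-(p,p) integral cycles*, Duke Math. J. 163 (2014); arXiv:1111.1652.

[BG] E. Bombieri, E. Giusti, *Harnack's inequality for elliptic differential equations on minimal surfaces*, Invent. Math. 15 (1972).

[Ca] R. Caniato, *Sharp partial regularity of weakly pseudoholomorphic maps into projective algebraic varieties*, arXiv:2611.24815.

[Ch] E. M. Chirka, *Complex Analytic Sets*, Kluwer, 1989.

[CR] R. Caniato, T. Rivière, *The unique tangent cone property for weakly holomorphic maps into projective algebraic varieties*, Duke Math. J. 172 (2023).

[CS] G. Caldini, A. Skorobogatova, *Hausdorff measure bounds for density-Q flat singularities of minimizing integral currents*, arXiv:2504.19234.

[DS] T.-C. Dinh, N. Sibony, *Density of positive closed currents, a theory of non-generic intersections*, arXiv:1203.5810.

[DSS] C. De Lellis, E. Spadaro, L. Spolaor, *Regularity theory for 2-dimensional almost minimal currents III: Blowup*, J. Differential Geom. 116 (2020), and Parts I and II.

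[El] F. Elkhadhra, *J-pluripolar subsets and currents on almost complex manifolds*, Math. Z. 264 (2010).

[Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[Ki] J. R. King, *The currents defined by analytic varieties*, Acta Math. 127 (1971).

[KW] B. Krummel, N. Wickramasekera, *Analysis of singularities of area-minimizing currents, Part IV*, arXiv:2611.40208.

[Li] Z. Liu, *On a conjecture of Almgren II: area-minimizing submanifolds with fractal singular sets on almost any manifold*, arXiv:2512.24859.

[MPSS] P. Minter, D. Parise, A. Skorobogatova, L. Spolaor, *Rectifiability of the singular set and uniqueness of tangent cones for semicalibrated currents*, arXiv:2409.03037.

[RT1] T. Rivière, G. Tian, *The singular set of J-holomorphic maps into projective algebraic varieties*, J. Reine Angew. Math. 570 (2004).

[RT2] T. Rivière, G. Tian, *The singular set of 1-1 integral currents*, Ann. of Math. 169 (2009).

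[Sp] L. Spolaor, *Almgren's type regularity for semicalibrated currents*, Adv. Math. 350 (2019).

[Ta] C. H. Taubes, *SW ⇒ Gr: from the Seiberg–Witten equations to pseudo-holomorphic curves*, J. Amer. Math. Soc. 9 (1996).

[Ti] D. Tischler, *Closed 2-forms and an embedding theorem for symplectic manifolds*, J. Differential Geom. 12 (1977).

[Wa] C. Wang, *Regularity and blow-up analysis for J-holomorphic maps*, Commun. Contemp. Math. 5 (2003).

[Z1] W. Zhang, *Intersection of almost complex submanifolds*, arXiv:1707.08253.

[Z2] W. Zhang, *From smooth to almost complex*, arXiv:2010.03858.
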